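# Sharp normal curvature bounds in the Euclidean ball: two problems of Gromov

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed connected hypersurface immersed in the unit ball with normal curvatures less than 3 is diffeomorphic to the standard sphere. The constant is sharp, and this answers a question of Gromov. In codimension at least two, we prove that a closed connected $n$-manifold immersed in the unit $N$-ball with normal curvatures less than $\sqrt2$ is $(2n-N+1)$-connected. This implies Gromov's conjecture that Clifford products of two spheres minimize normal curvature. We also show that the Veronese embeddings of projective spaces are asymptotically optimal.

## 1. Introduction

Throughout, $X$ is a smooth closed connected manifold of dimension $n\ge2$, and $B^N$ is the closed unit ball of $\mathbb R^N$. For a smooth immersion $f:X\to B^N$ with second fundamental form $\mathrm{II}$, put
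$$\kappa(f)=\max_{|v|=1}|\mathrm{II}(v,v)|,\qquad \mathcal C_N(X)=\inf_f\kappa(f).$$
Gromov [G1, G2] proposed computing $\mathcal C_N(X)$. Two of his basic problems are the following.

**Problem 1** [G1, Remark 1.1.H(a)]. A product of two spheres embeds in the unit ball as a hypersurface with $\kappa=3$. Can a closed hypersurface other than a sphere have $\kappa<3$? In particular, is $\mathcal C_3(T^2)=3$?

**Problem 2** [G1, §1]. The Clifford embedding of $S^a\times S^b$ in $B^{a+b+2}$ has $\kappa=\sqrt2$. Is it optimal? Gromov states this as a conjecture, and credits the case $a=b=1$ to Petrunin.

### Previous results

*Hypersurfaces.* The best general lower bound that I know of for Problem 1 is 2. When $\kappa<2$, Petrunin's angle estimate [P1, Lemma 4.1] shows that the hypersurface is star-shaped; see also [Q] and [CL]. Scalar curvature gives larger bounds for special manifolds, such as tori of high dimension [G1].

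*Arbitrary codimension.*

- Petrunin proved $\mathcal C_N(T^n)\ge\sqrt{3n/(n+2)}$ [P1]. He also proved that $\kappa<\sqrt{4/3}$ forces $X$ to be homeomorphic to a sphere [P2].
- Chodosh and Li [CL] improved "homeomorphic" to "diffeomorphic". They also proved $\mathcal C_N(S^1\times S^b)\ge\sqrt{3/2}$ for $b\ge2$, with equality for $N\ge2b+4$.
- Chow and Wan [CW] proved that the Veronese embedding of $\mathbb{RP}^3$ is optimal. They also classified the orientable 3-manifolds admitting $\kappa\le\sqrt{3/2}$.

*Submanifolds of the boundary sphere.* Clifford products are known to be optimal among hypersurfaces of the round sphere [Ge, G1]. For embedded submanifolds of $\partial B^N$, Theorem B below follows from the connectivity principle of Guijarro and Wilhelm [GW, Theorem B], which extends that of Wilking [W]. These results use the positive curvature of the ambient space, so they do not apply in the ball.

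### New results

**Theorem A.** *If $f:X^n\to B^{n+1}$ is an immersion with $\kappa(f)<3$, then $X$ is diffeomorphic to the standard sphere. More precisely, some hypersurface parallel to $f$ is embedded and star-shaped about the origin.*

**Theorem B.** *Let $N\ge n+2$. If $f:X^n\to B^N$ is an immersion with $\kappa(f)<\sqrt2$, then*
$$\pi_j(X)=0\qquad\text{for }1\le j\le 2n-N+1.$$
*In particular, if $N-n\le\lceil n/2\rceil+1$, then $X$ is a homotopy sphere.*

These theorems settle both problems in all dimensions.

**Corollary.** *For $1\le a\le b$,*
$$\mathcal C_N(S^a\times S^b)=\begin{cases}3,&N=a+b+1,\\ \sqrt2,& a+b+2\le N\le a+2b+1.\end{cases}$$

Thus the constants 3 and $\sqrt2$ are sharp. Together with [CL], the corollary determines $\mathcal C_N(S^1\times S^b)$, for $b\ge2$, in every ambient dimension $N\ge b+2$ except $N=2b+3$.

The connectivity range in Theorem B is also sharp. The Veronese embeddings of the real, complex, quaternionic and octonionic projective planes have $\kappa=\sqrt{4/3}$ and
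$$(n,N)=(2,5),\ (4,8),\ (8,14),\ (16,26);$$
see [P2, CL]. In each case $\pi_{2n-N+2}\ne0$.

Our last result shows that $\sqrt2$ is a threshold in unrestricted codimension as well.

**Theorem C.** *Let $j\ge2$ be an integer. Suppose that some product of $j^{j^3}$ positive-degree classes in $H^*(X;\mathbb Z/2)$ is nonzero. Then for every $N$,*
$$\mathcal C_N(X)^2\ge 2\left(1-j^{-2}\right)\cos^2(\pi/j).$$
*Consequently, $\inf_N\mathcal C_N(\mathbb{KP}^d)\to\sqrt2$ as $d\to\infty$, for $\mathbb K=\mathbb R,\mathbb C,\mathbb H$.*

The Veronese embedding of $\mathbb{KP}^d$ has $\kappa^2=2d/(d+1)$. Petrunin [P1] asked whether it is optimal for every $\mathbb{RP}^d$. Theorem C answers this only asymptotically; the exact question for $d\ge4$ is not settled here.

### The idea

The strategy for Theorems A and B comes from Guijarro and Wilhelm [GW], who build on Klingenberg's long homotopy lemma. Their index estimates apply only to long geodesics. They use these estimates to prove that a sublevel set of the energy is *connected*. The focal radius then provides a barrier that this connected set cannot cross, and this excludes the short geodesics.

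We use the same two steps on different spaces. For Theorem A, the connected set is $X$ with finitely many points removed, and the barrier comes from two parallel hypersurfaces. For Theorem B, the connected set lies in $X\times X$. The role of the index estimate is played by a dimension bound, obtained by intersecting the tubes around $f$ and $-f$ with a sphere.

## 2. Preliminaries

If $\kappa(f)\le R$, we may replace $f$ by $Rf$. In the proofs of the three theorems we therefore assume
$$|\mathrm{II}(v,v)|\le|v|^2,\qquad |f|\le R. \tag{1}$$
Give $X$ the induced metric, with distance function $d$. For $p\in\mathbb R^N$, let $h_p=\frac12|f-p|^2$. Its gradient is the tangential part of $f-p$, and
$$\operatorname{Hess}h_p(v,v)=|v|^2+\langle f-p,\mathrm{II}(v,v)\rangle\ge(1-|f-p|)\,|v|^2. \tag{2}$$

The following lemma is standard. Part (a) is a case of Schur's bow lemma, and part (c) will serve as our long homotopy lemma. Put
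$$D=\{(x,y)\in X\times X: d(x,y)<\pi\}.$$

**Lemma 1.** *Assume (1).*

(a) *If $x,y$ are joined by a geodesic of length $\ell\le2\pi$, then $|f(x)-f(y)|\ge2\sin(\ell/2)$.*

(b) *The injectivity radius of $X$ is at least $\pi$. Hence each $(x,y)\in D$ is joined by a unique minimizing geodesic $\gamma_{xy}:[0,1]\to X$, which depends continuously on $(x,y)$.*

(c) *Suppose that $K\subset X\times X$ is connected and meets the diagonal, and that $|f(x)-f(y)|<2$ on $K$. Then $K\subset D$.*

*Proof.* (a) Let $c:[0,\ell]\to\mathbb R^N$ be the image of the geodesic, with unit speed. Since $|c''|\le1$, the angle between $c'(s)$ and $c'(\ell/2)$ is at most $|s-\ell/2|\le\pi$. Therefore
$$\langle c(\ell)-c(0),c'(\ell/2)\rangle\ge\int_0^\ell\cos(s-\ell/2)\,ds=2\sin(\ell/2).$$

(b) By the Gauss equation, the sectional curvature is at most 1. Klingenberg's lemma then bounds the injectivity radius below by the smaller of $\pi$ and half the length of a shortest closed geodesic. By (a), closed geodesics have length at least $2\pi$.

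(c) By (a), the continuous function $d$ omits the value $\pi$ on $K$. It also takes the value 0 on $K$. ∎

## 3. Proof of Theorem A

We may assume (1) with $2<R<3$. Suppose first that $f$ has a global unit normal $\nu$. Write $d\nu=df\circ S$, where $S$ is self-adjoint and $-I\le S\le I$.

Let $h=\frac12|f|^2$, and let $\varphi_t$ be the flow of $Z=\nabla h$. Then
$$Z\left(\tfrac12|f\pm\nu|^2\right)=\langle (I\pm S)Z,Z\rangle\ge0. \tag{3}$$
So *both* $|f+\nu|$ and $|f-\nu|$ are nondecreasing along the flow. Define
$$U_\pm=\{x\in X:\ |f\pm\nu|(\varphi_t x)>R-1\text{ for some }t\ge0\},$$
$$P=\{x\in X:\ Z(x)=0,\ |f(x)|\le R-2\}.$$
The sets $U_\pm$ are open. Since $R-2<1$, inequality (2) shows that each point of $P$ is a nondegenerate local minimum of $h$. Thus $P$ is compact and discrete, hence finite.

At a critical point of $h$ with $|f|=r$ we have $f=\pm r\nu$, so
$$\{|f+\nu|,\ |f-\nu|\}=\{r+1,\ |r-1|\}. \tag{4}$$
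Every forward orbit has a limit point as $t\to\infty$, and every such limit point is critical.

**The sets $U_+$ and $U_-$ are disjoint.** Suppose that $x$ lies in both. By (3), both numbers in (4) exceed $R-1$ at a limit point of its orbit. This is impossible, because $0\le r\le R$ and $R>2$ give $|r-1|\le R-1$.

**Their union is $X\setminus P$.** Points of $P$ are fixed by the flow, so by (4) they lie in neither set.

Conversely, let $x\notin U_+\cup U_-$, and let $z$ be a limit point of its forward orbit. Both numbers in (4) are at most $R-1$ at $z$. Hence $z\in P$, and $z$ is a strict local minimum of $h$. But $h(\varphi_tx)\le h(z)$ for all $t\ge0$, and the orbit enters every neighbourhood of $z$. So the orbit contains the fixed point $z$, which means that $x=z\in P$.

**Conclusion.** Since $n\ge2$ and $P$ is finite, $X\setminus P$ is connected and nonempty. Therefore exactly one of $U_+$ and $U_-$ is empty. After changing the sign of $\nu$ if necessary, we have $U_-=\emptyset$. Then $|f-\nu|\le R-1$ everywhere, and so
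$$\langle f,\nu\rangle=1+\langle f-\nu,\nu\rangle\ge2-R.$$

Choose $s$ with $R-2<s<1$, and let $F=f+s\nu$. Since $I+sS$ is invertible, $F$ is an immersion with unit normal $\nu$. Moreover,
$$\langle F,\nu\rangle\ge2-R+s>0.$$
Hence $F/|F|:X\to S^n$ is a local diffeomorphism. It is a covering because $X$ is compact, and so it is a diffeomorphism because $n\ge2$. Thus $F$ is embedded and star-shaped.

Finally, suppose that $f$ has no global unit normal. Apply the argument to the connected double cover of $X$ consisting of the unit normals. Its deck involution preserves $f$ and reverses $\nu$, so it interchanges $U_+$ and $U_-$. This contradicts the fact that exactly one of them is empty. ∎

## 4. Proof of Theorem B

Assume (1) with $R<\sqrt2$. Put $m=2n-N+1$; we may assume $m\ge1$. Let $Y=X\times X$, let $S^{N-1}$ be the sphere of radius **one** about the origin, and define
$$W=\{(x,y,p)\in Y\times S^{N-1}:\ |f(x)-p|<1,\ |f(y)+p|<1\}.$$
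For a unit vector $p$, the two defining inequalities are equivalent to
$$\langle p,f(x)\rangle>\tfrac12|f(x)|^2,\qquad \langle p,-f(y)\rangle>\tfrac12|f(y)|^2. \tag{5}$$
Let $V\subset Y$ be the projection of $W$. It is open, so $K=Y\setminus V$ is compact.

**Lemma 2.** *The set $K$ contains the diagonal, and $|f(x)-f(y)|<2$ on $K$.*

*Proof.* The inequalities (5) are incompatible when $x=y$. So $K$ contains the diagonal.

Suppose that $\langle f(x),f(y)\rangle<0$. Then $f(x)$ and $-f(y)$ are nonzero and make an angle less than $\pi/2$. Their unit bisector $p$ satisfies
$$\langle p,f(x)\rangle>\frac{|f(x)|}{\sqrt2}>\frac{|f(x)|^2}{2},$$
and likewise for $-f(y)$. Thus $(x,y)\in V$.

It follows that $\langle f(x),f(y)\rangle\ge0$ on $K$. Hence $|f(x)-f(y)|^2\le2R^2<4$ on $K$. ∎

The next lemma replaces the index estimate of [GW].

**Lemma 3.** *For every local system $L$ of abelian groups on $V$, we have $H_k(V;L)=0$ for all $k\ge N-1$.*

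*Proof.* **Step 1: the projection $W\to V$ has a continuous section.** A unit vector that satisfies (5) at $(x,y)$ also satisfies it nearby. The inequalities (5) are preserved under convex combinations in $p$. A partition of unity therefore gives a continuous map $p:V\to B^N$ satisfying (5).

The right sides of (5) are nonnegative. Hence $p$ never vanishes, and $p/|p|$ also satisfies (5). This gives the section. It now suffices to prove the same vanishing statement for $W$.

**Step 2: $W$ deformation retracts onto an $(N-1)$-manifold.** Let
$$\Omega=\{(x,p)\in X\times\mathbb R^N:|f(x)-p|<1\},\qquad T=\{(x,p)\in\Omega:\nabla h_p(x)=0\}.$$
By (2), the Hessian of $h_p$ at $x$ is positive definite for $(x,p)\in\Omega$. By the implicit function theorem, $T$ is a manifold and its projection to $\mathbb R^N$ is a local diffeomorphism.

Given $(x,p)\in\Omega$, put $\rho=|f(x)-p|<1$, and let $x_t$ be the orbit of $x$ under $-\nabla h_p$. For $t\ge0$ we have $|f(x_t)-p|\le\rho$. So (2) gives
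$$\frac d{dt}|\nabla h_p(x_t)|^2\le-2(1-\rho)\,|\nabla h_p(x_t)|^2.$$
The speed of $x_t$ is therefore at most $e^{-(1-\rho)t}$. Hence $x_t$ converges as $t\to\infty$, locally uniformly in $(x,p)\in\Omega$. The maps $(x,p)\mapsto(x_t,p)$, for $t\in[0,\infty]$, form a deformation retraction of $\Omega$ onto $T$ that preserves $p$.

Apply this retraction simultaneously to $(x,p)$ and $(y,-p)$. We obtain a deformation retraction of $W$ onto
$$E=\{(x,y,p)\in Y\times S^{N-1}:\ (x,p)\in T,\ (y,-p)\in T\}.$$
This is an $(N-1)$-manifold without boundary, and its projection to $S^{N-1}$ is a local diffeomorphism.

**Step 3: $E$ has no compact component.** A compact component would cover $S^{N-1}$. Since $S^{N-1}$ is simply connected, this covering would be a diffeomorphism. We would obtain a continuous map $\xi:S^{N-1}\to X$ with
$$|f(\xi(p))-p|<1\qquad\text{for all }p\in S^{N-1}.$$
Straight segments then give a homotopy in $\mathbb R^N\setminus\{0\}$ from $f\circ\xi$ to the inclusion of $S^{N-1}$. So $f\circ\xi:S^{N-1}\to\mathbb R^N\setminus\{0\}$ is nonzero on $H_{N-1}$. But this map factors through the manifold $X\setminus f^{-1}(0)$, which has dimension $n<N-1$. This is a contradiction.

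An $(N-1)$-manifold with no compact component has zero homology in degrees at least $N-1$, for every local system. So the same holds for $W$, and by Step 1 for $V$. ∎

We now use sheaf cohomology, since $K$ need not be locally contractible. On manifolds it agrees with singular cohomology.

Let $L$ be a local system on $Y$, and let $\mathrm{or}$ denote the orientation system. Poincaré duality on the $2n$-manifold $V$ and Lemma 3 give
$$H^j_c(V;L)\cong H_{2n-j}(V;L\otimes\mathrm{or})=0\qquad\text{for }j\le m.$$
Consider the exact sequence
$$H^j_c(V;L)\to H^j(Y;L)\to H^j(K;L)\to H^{j+1}_c(V;L)$$
(see [B] for this sequence and for duality). Since $m\ge1$, it has two consequences.

**(i)** Every locally constant section of $L$ over $K$ extends to a locally constant section over $Y$.

**(ii)** The restriction $H^j(Y;L)\to H^j(K;L)$ is injective for $j\le m$.

**The set $K$ lies in $D$.** Apply (i) with $L=\mathbb Z$. Since $Y$ is connected, every locally constant integer-valued function on $K$ is constant. So $K$ is connected. Lemma 2 and Lemma 1(c) now give $K\subset D$.

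**The manifold $X$ is simply connected.** Let $L$ be the local system whose fibre at $(x,y)$ is the free abelian group on the homotopy classes, with fixed endpoints, of paths from $x$ to $y$. By Lemma 1(b), the assignment $(x,y)\mapsto[\gamma_{xy}]$ is a locally constant section of $L$ over $D$. By (i), its restriction to $K$ extends to a section over $Y$.

At $(x,x)\in K$, this section is the class of the constant path. For a loop $\alpha$ based at $x$, transport along $t\mapsto(x,\alpha(t))$ sends this class to $[\alpha]$. A global section is invariant under transport, so $\alpha$ is null-homotopic.

**The higher homotopy groups vanish.** Let $G$ be an abelian group, let $1\le j\le m$, and let $u\in H^j(X;G)$. The geodesics $\gamma_{xy}$ give a homotopy between the two projections $D\to X$. Hence the class
$$\mathrm{pr}_1^*u-\mathrm{pr}_2^*u\in H^j(Y;G)$$
vanishes on $D$, and therefore on $K$. By (ii), it vanishes on $Y$. Restricting it to a slice $X\times\{y\}$ gives $u=0$.

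Now take $G=H_j(X;\mathbb Z)$. The universal coefficient theorem gives $H_j(X;\mathbb Z)=0$ for $1\le j\le m$. By the Hurewicz theorem, $X$ is $m$-connected.

Finally, if $N-n\le\lceil n/2\rceil+1$, then $m\ge\lfloor n/2\rfloor\ge1$. By Poincaré duality, $X$ is a simply connected homology sphere, hence a homotopy sphere. ∎

## 5. Proof of the Corollary

The product $S^a\times S^b$ is not a sphere, so Theorem A gives $\mathcal C_{a+b+1}(S^a\times S^b)\ge3$.

For the reverse inequality, write points of $S^b$ as $(s,w)\in\mathbb R\times\mathbb R^b$. Consider the standard tube
$$S^a\times S^b\to\mathbb R^{a+1}\times\mathbb R^b,\qquad (u,(s,w))\mapsto((2+s)u,\,w).$$
Its squared norm is $5+4s\le9$. Its principal curvatures are $1$ and $s/(2+s)\in[-1,\frac13]$. Scaling by $\frac13$ gives an embedding in the unit ball with $\kappa=3$.

Now let $a+b+2\le N\le a+2b+1$. Then $a\le2(a+b)-N+1$, while $\pi_a(S^a\times S^b)\ne0$. So Theorem B gives $\mathcal C_N(S^a\times S^b)\ge\sqrt2$. The Clifford product
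$$S^a(1/\sqrt2)\times S^b(1/\sqrt2)\subset B^{a+b+2}\subset B^N$$
attains this value. ∎

## 6. Proof of Theorem C

We look for many points whose mutual distances are close to $\pi$. This extends the use of three such points in [P2].

Assume (1), where $R$ is the curvature $\kappa$ of the original immersion. Put $k=j^2$ and $M=j^{jk}$. Choose a maximal set $A\subset X$ whose points have mutual distances at least $\pi$. This set is finite. The open balls of radius $\pi$ about its points cover $X$, and they are contractible by Lemma 1(b).

**Some point lies in at least $M$ of these balls.** Suppose not. We use a standard refinement argument. Let $(\phi_z)_{z\in A}$ be a partition of unity subordinate to the balls. For nonempty $I\subset A$, let $U_I$ be the open set on which
$$\min_{z\in I}\phi_z>\max\big(\{0\}\cup\{\phi_z:z\notin I\}\big).$$
These sets cover $X$, and each lies in one of the balls. They are empty when $|I|\ge M$. Also, $U_I\cap U_{I'}=\emptyset$ whenever $I\ne I'$ and $|I|=|I'|$.

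Grouping them by $|I|$, we cover $X$ by $M-1$ open sets, on each of which every positive-degree class of $X$ vanishes. Every product of $M-1$ positive-degree classes is then zero. This contradicts the hypothesis.

**An almost equilateral set exists.** We now have a point $y$ and distinct $z_1,\dots,z_M\in A$ with $d(y,z_i)<\pi$. Let $\gamma_i=\gamma_{yz_i}$. For $i\ne l$, the function $t\mapsto d(\gamma_i(t),\gamma_l(t))$ is $2\pi$-Lipschitz. It equals $0$ at $t=0$ and is at least $\pi$ at $t=1$. So there is a $t\in\{1/j,2/j,\dots,1\}$ with
$$|d(\gamma_i(t),\gamma_l(t))-\pi|\le2\pi/j.$$
Colour the pair $\{i,l\}$ by one such $t$.

By the standard bound in Ramsey's theorem, every $j$-colouring of the pairs in a set of size $j^{jk}$ has a monochromatic subset of size $k$. Evaluating the corresponding geodesics at their common colour $t$ gives points $x_1,\dots,x_k$ whose mutual distances are within $2\pi/j$ of $\pi$. By Lemma 1(a),
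$$2k(k-1)\cos^2\frac\pi j\le\sum_{i<l}|f(x_i)-f(x_l)|^2=k\sum_i|f(x_i)|^2-\Big|\sum_if(x_i)\Big|^2\le k^2R^2.$$
This is the claimed inequality.

In $H^*(\mathbb{KP}^d;\mathbb Z/2)$, the $d$-th power of the generator is nonzero. So we may let $j\to\infty$ as $d\to\infty$. The Veronese embeddings give the matching upper bound. ∎
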